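\documentclass[11pt,a4paper,abstract=true,parskip=half-]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Essential m-dissipativity and the Euler limit of dissipative particle dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the compressible isothermal Euler equations from dissipative particle dynamics, a Langevin dynamics whose multiplicative noise acts on pairs of nearby particles and conserves momentum. The limit holds in every dimension $d\ge2$, as long as the Euler solution is continuously differentiable and avoids phase transitions. Olla, Varadhan and Yau obtained an Euler limit for a different noise, after modifying the kinetic energy so that velocities are bounded. Here the kinetic energy is quadratic, and the range of the noise and the density may be arbitrarily small. We first prove essential m-dissipativity of the Kolmogorov operator, which yields the dynamics and its entropy production. The commutator of the noise with the Hamiltonian part then deforms clusters of interacting particles. A sufficiently large cluster can be deformed so as to reach every other particle, and this forces the local states to be Gibbs states. Such clusters exist in all states near equilibrium, and we show that no other states have to be classified.
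\end{abstract}

\section{Introduction}

This paper concerns the large-scale behaviour of dissipative particle dynamics (DPD), a widely used particle model for fluids \cite{HK,EW,GW}. For $N$ particles on the torus $\T_\ell=\R^d/\ell\mathbb Z^d$, $d\ge2$, it reads
\begin{equation}\label{eq:sde}
\begin{aligned}
\mathrm dx_i&=v_i\dd t,\\
\mathrm dv_i&=\sum_{j\ne i}\Big(-\nabla\phi(x_{ij})\dd t-\gamma\sigma_{ij}^2\,(e_{ij}\cdot v_{ij})\,e_{ij}\dd t+\sqrt{2\gamma}\,\sigma_{ij}\,e_{ij}\dd B^{ij}_t\Big).
\end{aligned}
\end{equation}
Here $x_{ij}$ is the shortest representative of $x_i-x_j$, and $v_{ij}=v_i-v_j$, $e_{ij}=x_{ij}/|x_{ij}|$, $\sigma_{ij}=\sigma(|x_{ij}|)$. The friction $\gamma$ is positive, and the $B^{ij}=B^{ji}$, $i<j$, are independent real Brownian motions. We fix $0<r_0\le R$, let $\ell>2R$ be an integer, and assume the following throughout.

\begin{assumption}[P]
The potential $\phi:\R^d\to[0,\infty)$ is radial and Lipschitz, with $\phi(0)>0$ and $\phi(x)=0$ for $|x|\ge R$. Its gradient is locally Lipschitz on $\R^d\setminus\{0\}$.
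\end{assumption}
\begin{assumption}[$\Sigma$]
The weight $\sigma:[0,\infty)\to[0,\infty)$ is Lipschitz, positive on $(0,r_0)$ and zero on $[R,\infty)$.
\end{assumption}

With $\Phi=\sum_{i<j}\phi(x_{ij})$, the Kolmogorov operator of \eqref{eq:sde} is $L=S-A$, where
\begin{gather*}
S=-\gamma\sum_{i<j}Y_{ij}^*Y_{ij},\qquad A=\nabla\Phi\cdot\nabla_v-v\cdot\nabla_x,\\
Y_{ij}=\sigma_{ij}e_{ij}\cdot(\nabla_{v_i}-\nabla_{v_j}),\qquad Y_{ij}^*=-Y_{ij}+\sigma_{ij}e_{ij}\cdot v_{ij}.
\end{gather*}
For continuous $\lambda:\T_1\to\R$ and $u:\T_1\to\R^d$, the \emph{local Gibbs measure} $\mu_\ell^{\lambda,u}$ is the probability measure on finite configurations whose $N$-particle part is
\[
\frac{\mathrm e^{-\Phi}}{Z_\ell(\lambda)\,N!}\prod_{i=1}^N(2\pi)^{-d/2}\,\mathrm e^{\lambda(x_i/\ell)-|v_i-u(x_i/\ell)|^2/2}\dd x_i\dd v_i .
\]
We write $\mu_\ell=\mu_\ell^{0,0}$. For constant $\lambda$, the limit $P(\lambda)=\lim_\ell\ell^{-d}\log Z_\ell(\lambda)$ is the thermodynamic pressure. It is convex and nondecreasing. The dynamics conserves mass and momentum, so on the time scale $\ell$ one expects the isothermal Euler equations
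\begin{equation}\label{eq:euler}
\partial_t\rho+\Div(\rho u)=0,\qquad \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P(\lambda)=0,\qquad \rho=P'(\lambda).
\end{equation}

DPD was designed to reproduce fluid equations. These were derived formally by Espa\~nol \cite{Es} and by Marsh, Backx and Ernst \cite{MBE}, but we know of no proof. Shardlow and Yan \cite{SY} proved geometric ergodicity for $d=1$ at high density; see \cite{LS,WS} for later accounts. Results at fixed particle number, however, do not control the limit $\ell\to\infty$.

The closest earlier result is due to Olla, Varadhan and Yau \cite{OVY}. Using the relative entropy method \cite{Yau}, they derived the full Euler system from Hamiltonian particles with an energy-conserving noise. Their noise acts at arbitrary distances, and their kinetic energy has bounded gradient. Liverani and Olla \cite{LO}, and Fritz, Liverani and Olla \cite{FLO}, studied the stationary states for an energy-conserving noise of finite range, without removing the restriction on the kinetic energy from the Euler limit. Their results do not cover the DPD noise, which has only one direction per pair. Euler limits with quadratic kinetic energy are known for oscillator chains \cite{BO}, and isothermal Euler equations have been derived from a kinetic flocking equation \cite{KMT}.

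Langevin dynamics with multiplicative noise was treated by Bertram and Grothaus \cite{BG}. They prove that test functions form a core for $S-A$, although the diffusion coefficients are only locally Lipschitz. They then use $A$ to carry the coercivity of $S$ from velocities to positions, and they bound the resulting error by applying $S$ to a function that is linear in the velocity. We follow them in first proving a core property, see Theorem~\ref{thm:core}; Proposition~\ref{prop:balanced} and \eqref{eq:viscous} loosely resemble their other two steps. Their coercivity estimates need uniform ellipticity in the velocities, which fails badly here: at low density most particles feel no noise at a given time.

Two observations overcome this. First, the commutators $[A,Y_{ij}]$ can stretch a cluster of $n$ interacting particles to a length of order $n$. A ball of that radius typically contains of order $n^d$ particles, so a large cluster can go on absorbing particles forever. Second, the entropy method needs a classification only of those ergodic states whose excess free energy is small, and these always contain such a cluster. The use of commutators and of cluster deformations goes back to \cite{LO}. Growth from a rare large seed is familiar from bootstrap percolation \cite{vE}. We handle concentration of energy as in weak--strong uniqueness for measure-valued solutions \cite{BDS}.

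Writing $\Ent$ for relative entropy, we can state the main result.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $J$ be an open interval on which $P$ is $C^3$ with $P''>0$. Let $(\lambda,u)\in C^1([0,T]\times\T_1;J\times\R^d)$ solve \eqref{eq:euler}. Let $\gamma=\gamma_\ell$ satisfy $\ell\gamma_\ell\to\infty$ and $\gamma_\ell/\ell\to0$; in particular, $\gamma$ may be constant. Denote by $f_{\ell,t}$ the law of \eqref{eq:sde} at time $\ell t$. If
\[
\lim_{\ell\to\infty}\ell^{-d}\Ent\big(f_{\ell,t}\,\big|\,\mu_\ell^{\lambda(t),u(t)}\big)=0
\]
holds for $t=0$, then it holds for every $t\in[0,T]$.
\end{theorem}

As in \cite{OVY}, the theorem gives no rate and says nothing after shocks have formed. Energy is not conserved by DPD, so the cubic energy current, which is the obstacle in \cite{OVY}, does not occur. That problem is not solved here. In summary, we obtain:
\begin{itemize}
\item essential m-dissipativity of the DPD operator and global solutions for almost all initial data, see Theorem~\ref{thm:core};
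\item the Gibbs property of infinite-volume states from local identities for the noise and its first commutator, see Theorem~\ref{thm:gibbs};
\item convergence of the empirical density and momentum to the solution of \eqref{eq:euler}, with no hypothesis on $P$ at low density, see Section~\ref{sec:appl}.
\end{itemize}

\section{The thermodynamic setting}

Let $\Omega$ be the Polish space of configurations $\omega=\{z_i=(x_i,v_i)\}$ in $\R^d\times\R^d$, counted with multiplicity, for which the number $\omega(\Lambda)$ of positions in each bounded set $\Lambda$ is finite. Its topology is given by bounded continuous test functions with bounded support in $x$. A \emph{state} is a translation invariant probability measure $Q$ on $\Omega$, and $Q^x$ is the law of its positions. Ergodicity always refers to translations. Balls $B_r(x)$ are open, and $B_r=B_r(0)$.

For a quantity $o_i$ attached to particle $i$, put $\langle o_i\rangle_Q=\E_Q\sum_{x_i\in[0,1]^d}o_i$. We use
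\[
\eps_i=\tfrac14|v_i|^2+\tfrac12\sum_{j\ne i}\phi(x_{ij}),\qquad
\Pi_{u,i}=(v_i-u)\otimes(v_i-u)-\tfrac12\sum_{j\ne i}x_{ij}\otimes\nabla\phi(x_{ij}),
\]
and set $\rho(Q)=\langle1\rangle_Q$, $p(Q)=\langle v_i\rangle_Q$, $\eps(Q)=\langle\eps_i\rangle_Q$ and $\Pi_u(Q)=\langle\Pi_{u,i}\rangle_Q$. Covering $\Lambda$ by small cubes, within each of which $\phi(x_{ij})\ge\phi(0)/2$, gives
\begin{equation}\label{eq:super}
\omega(\Lambda)^2+\sum_{x_i\in\Lambda}|v_i|^2+\Big(\sum_{x_i\in\Lambda}(1+|v_i|)\Big)^{4/3}\le C_\Lambda\Big(1+\sum_{x_i\in\Lambda}\eps_i\Big).
\end{equation}
The reduced Campbell measures of $Q$ are defined by
\[
\int F\dd\mathsf C_n=\E_Q\sum_{\mathbf z}F(\mathbf z,\omega\setminus\mathbf z),
\]
where $\mathbf z=(\mathbf x,\mathbf v)$ runs over the ordered $n$-tuples of distinct particles of $\omega$. Put $\Phi(x|\omega)=\sum_j\phi(x-x_j)$. We call $Q^x$ a \emph{Gibbs measure with parameter $\lambda$} if its first Campbell measure is
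\begin{equation}\label{eq:gnz}
\mathsf C_1(\mathrm dx,\mathrm d\omega)=\mathrm e^{\lambda-\Phi(x|\omega)}\dd x\,Q^x(\mathrm d\omega).
\end{equation}
By \cite{NZ} this is equivalent to the Dobrushin--Lanford--Ruelle equations.

Let $\pi$ be the Poisson process with intensity $(2\pi)^{-d/2}\mathrm e^{-|v|^2/4}\dd x\dd v$, whose particle density is $c_d=2^{d/2}$. Let $h(Q)$ be the specific entropy of $Q$ relative to $\pi$, and $h_0(Q^x)$ that of $Q^x$ relative to the unit Poisson process. We use the following standard facts, see \cite{GZ} and \cite[Chapter~15]{Ge}. Specific entropy is the limit, and the supremum, of the relative entropy per volume along dilates of any parallelepiped. It is lower semicontinuous, and it equals the average of its values on the ergodic components.

A state is \emph{regular} if $h(Q)+\eps(Q)<\infty$. It is then locally absolutely continuous with respect to $\pi$, so its positions are almost surely in general position. For regular $Q$ and constants $\lambda,u$, define the excess free energies
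\begin{align*}
\F_\lambda(Q^x)&=h_0(Q^x)-1+\big\langle\tfrac12\textstyle\sum_{j\ne i}\phi(x_{ij})\big\rangle_Q-\lambda\rho(Q)+P(\lambda),\\
\F_{\lambda,u}(Q)&=h(Q)-c_d+\eps(Q)-\big(\lambda-\tfrac12|u|^2\big)\rho(Q)-u\cdot p(Q)+P(\lambda).
\end{align*}
By the chain rule, $\F_{\lambda,u}(Q)-\F_\lambda(Q^x)$ is the specific conditional entropy of the velocities relative to independent $\mathcal N(u,\Id)$ variables. It is thus nonnegative. It equals $\frac12\rho(Q)|u'-u|^2$ if, given the positions, the velocities are independent with law $\mathcal N(u',\Id)$.

Our potential is superstable and of finite range, so the variational principle holds.

\begin{theorem}[{\cite{De}}]\label{thm:vp}
We have $\F_\lambda(Q^x)\ge0$, with equality if and only if $Q^x$ is a Gibbs measure with parameter $\lambda$.
\end{theorem}

The classical virial theorem is a consequence.

\begin{lemma}\label{lem:virial}
Let $Q$ be regular, with $Q^x$ a Gibbs measure with parameter $\lambda'$ and with independent $\mathcal N(u',\Id)$ velocities. Then $\Pi_u(Q)=P(\lambda')\Id+\rho(Q)(u'-u)\otimes(u'-u)$.
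\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:vp} to the image of $Q^x$ under a matrix $G$ near $\Id$, and multiply by $\det G$. With $\rho=\rho(Q)$, this gives
\[
h_0(Q^x)-1-\rho\log\det G+\big\langle\tfrac12\textstyle\sum_{j\ne i}\phi(Gx_{ij})\big\rangle_Q-\lambda'\rho+P(\lambda')\det G\ge0,
\]
with equality at $G=\Id$. Differentiating there yields $\langle\frac12\sum_{j\ne i}x_{ij}\otimes\nabla\phi(x_{ij})\rangle_Q=(\rho-P(\lambda'))\Id$. The kinetic part of $\Pi_u(Q)$ is $\rho\,\Id+\rho(u'-u)\otimes(u'-u)$.
\end{proof}

We also need two facts in finite volume. For continuous $\lambda$,
\begin{equation}\label{eq:Z}
\ell^{-d}\log Z_\ell(\lambda)\to\int_{\T_1}P(\lambda(y))\dd y .
\end{equation}
Indeed, divide $\T_\ell$ into large cubes. Dropping the interaction between cubes gives the upper bound, and leaving corridors of width $R$ empty gives the lower bound. Next, let $\pi_\ell$ be the analogue of $\pi$ on $\T_\ell$, and put $w(y,v)=\lambda(y)+u(y)\cdot v-\frac12|u(y)|^2$. Comparing densities shows
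\begin{equation}\label{eq:ent}
\Ent(f|\mu_\ell^{\lambda,u})=\Ent(f|\pi_\ell)-c_d\ell^d+\E_f\sum_i\big(\eps_i-w(x_i/\ell,v_i)\big)+\log Z_\ell(\lambda).
\end{equation}

\section{The Euler limit of dissipative particle dynamics}

In this section we prove Theorem~\ref{thm:main}. The proofs of Theorems~\ref{thm:core} and~\ref{thm:gibbs} are deferred to Sections~\ref{sec:core} and~\ref{sec:gibbs}.

\subsection{The dynamics and its entropy production}

Fix $N$, $\ell$ and $\gamma$. Let $E\subset(\T_\ell\times\R^d)^N$ be the open set where the positions are distinct, and put $\mathcal H=\Phi+\frac12|v|^2$. Let $\mu$ be the probability measure proportional to $\mathrm e^{-\mathcal H}\dd x\dd v$, and set $H=L^2(E,\mu)$ and $D=C_c^\infty(E)$.

\begin{theorem}\label{thm:core}
The operators $(L,D)$ and $(S+A,D)$ are essentially m-dissipative on $H$. Their closures generate mutually adjoint Markov semigroups $T_t$ and $T_t^*$. For $\mu$-almost every initial point, \eqref{eq:sde} has a unique solution in $E$ for all times, and its transition semigroup is $T_t$.
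\end{theorem}

If $N$ is random, we label the particles at random and take expectations first at fixed $N$.

\begin{proposition}\label{prop:diss}
Let $f_t$ be the law of \eqref{eq:sde} at time $t$, with $\Ent(f_0|\mu_\ell)<\infty$. Then $\Ent(f_t|\mu_\ell)\le\Ent(f_0|\mu_\ell)$. Let further $g_{ij}(s,x,v)$ be measurable and $C^1$ in $(v_i,v_j)$, with $g_{ij}$ and $Y_{ij}g_{ij}$ bounded for each $N$. Then
\[
\Big|\E\int_0^t\sum_{i<j}Y_{ij}^*g_{ij}\dd s\Big|^2\le\gamma^{-1}\Ent(f_0|\mu_\ell)\;\E\int_0^t\sum_{i<j}g_{ij}^2\dd s .
\]
\end{proposition}
\begin{proof}
By the chain rule for entropy and the Cauchy--Schwarz inequality, we may fix $N$. We identify $f_t$ with its density $T_t^*f_0$. If $\beta\in C^2(\R)$ has bounded second derivative, then
\[
(L^*f,\beta'(f))_H=-\gamma\int\beta''(f)\sum_{i<j}|Y_{ij}f|^2\dd\mu
\]
for $f\in D$, and by the core property for $f\in D(L^*)$. Suppose that $f_0\in D(L^*)$ lies between two positive constants. The same bounds hold for $f_s$, and we take $\beta(r)=r\log r$ on that range. This gives
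\[
\Ent(f_t|\mu)+\gamma\int_0^t\!\!\int\sum_{i<j}\frac{|Y_{ij}f_s|^2}{f_s}\dd\mu\dd s=\Ent(f_0|\mu).
\]
Both claims follow, since $\int f_sY_{ij}^*g_{ij}\dd\mu=\int g_{ij}Y_{ij}f_s\dd\mu$.

A general $f_0$ is a limit of such densities in $L^1$ and in entropy: truncate, normalise and apply $k(k-L^*)^{-1}$. The first claim passes to the limit by lower semicontinuity. So does the second, because the entropy bound makes $|v|$ uniformly integrable.
\end{proof}

\subsection{Balanced states}

Consider the divergence-free vector fields
\[
K_{ij}=x_{ij}\cdot(\nabla_{v_i}-\nabla_{v_j}),\qquad
M_{ij}=x_{ij}\cdot(\nabla_{x_i}-\nabla_{x_j})-v_{ij}\cdot(\nabla_{v_i}-\nabla_{v_j}),
\]
and put $K_{ij}^*=-K_{ij}+(K_{ij}\mathcal H)$ and $M_{ij}^*=-M_{ij}+(M_{ij}\mathcal H)$. Where $0<|x_{ij}|<r_0$, the field $K_{ij}$ is a multiple of $Y_{ij}$. It commutes with $\nabla\Phi\cdot\nabla_v$, and a direct computation gives
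\begin{equation}\label{eq:comm}
[A,K_{ij}]=M_{ij},\qquad [A,K_{ij}^*]=M_{ij}^* .
\end{equation}

\begin{definition}\label{def:balanced}
For a regular state $Q$ and $m,n\in\mathbb N$, let $q_{m,n}$ be the Lebesgue density of $\mathsf C_n(\mathrm d\mathbf z,\{\omega(B_m)=0\})$ on $(B_m\times\R^d)^n$. We call $Q$ \emph{balanced} if every function $g=\mathrm e^{\mathcal H}q_{m,n}$ satisfies, for all $i\ne j$,
\[
K_{ij}g=M_{ij}g=0\quad\text{in distributions on }U_{ij}=\{x_i,x_j\in B_{m-R},\ 0<|x_{ij}|<r_0\}.
\]
A particle at $x$ is \emph{$k$-fertile} if $\omega(B_{2^{j-1}r_0}(x))\ge2^{j+3}+d$ for $0\le j\le k$. It is \emph{fertile} if this holds for all $j\ge0$.
\end{definition}

\begin{theorem}\label{thm:gibbs}
Let $Q$ be an ergodic balanced state which has a fertile particle with positive probability. Then there are $\lambda'\in\R$ and $u'\in\R^d$ such that $Q^x$ is a Gibbs measure with parameter $\lambda'$ and, given the positions, the velocities are independent with law $\mathcal N(u',\Id)$.
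\end{theorem}

Fertility is not a local property, but it is stable near equilibrium.

\begin{lemma}\label{lem:fertile}
For every compact $J_0\subset\R$ there is $\delta>0$ such that each regular state with $\F_\lambda(Q^x)<\delta$ for some $\lambda\in J_0$ has a fertile particle with positive probability.
\end{lemma}
\begin{proof}
Let $\iota_k(Q^x)$ be the density of $k$-fertile particles. Consider the particles which violate the condition with index $j$. A ball of radius $2^{j-2}r_0$ that contains one of them, at $x$, lies in $B_{2^{j-1}r_0}(x)$. It therefore contains fewer than $2^{j+3}+d$ particles. Summing over $j>k$, we see that a state without fertile particles satisfies
\begin{equation}\label{eq:count}
\iota_k(Q^x)\le C_d\,r_0^{-d}\,2^{-k(d-1)}\qquad\text{for all }k\ge-1 .
\end{equation}

Suppose the lemma fails along $Q_n$ and $\lambda_n\to\lambda$, with $\F_{\lambda_n}(Q_n^x)\to0$. By the positional part of \eqref{eq:super}, the entropies $h_0(Q_n^x)$ and the second moments of $\omega(\Lambda)$ are bounded. So a subsequence converges weakly to some $Q^x$, and the densities converge. By lower semicontinuity and Theorem~\ref{thm:vp}, $Q^x$ is a Gibbs measure. Being $k$-fertile is an open local condition, so $Q^x$ satisfies \eqref{eq:count}. Hence it has no fertile particles.

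On the other hand, $Q^x$-almost every configuration is nonempty and therefore has positive asymptotic density. As $d\ge2$, there is $n$ such that, with positive probability,
\[
\omega(B_{2^{j-2}r_0})+n\ge2^{j+3}+d\qquad\text{for all }j\ge0 .
\]
If we add $n$ particles in $B_{r_0/4}$ to such a configuration, they are fertile. Applying \eqref{eq:gnz} $n$ times shows that fertile particles occur with positive probability, a contradiction.
\end{proof}

We can now bound the deviation of the stress from its linearisation,
\[
\mathcal R_{\lambda,u}(Q)=\Pi_u(Q)-\Big(P(\lambda)+\frac{P'(\lambda)}{P''(\lambda)}\big(\rho(Q)-P'(\lambda)\big)\Big)\Id .
\]

\begin{proposition}\label{prop:rem}
For $(\lambda,u)$ in a compact subset of $J\times\R^d$, there is $C<\infty$ such that $|\mathcal R_{\lambda,u}(Q)|\le C\F_{\lambda,u}(Q)$ for all ergodic balanced states $Q$.
\end{proposition}
\begin{proof}
By \eqref{eq:super}, $|\mathcal R_{\lambda,u}(Q)|\le C(1+\eps(Q))\le C'(1+\F_{\lambda,u}(Q))$. This settles the case $\F_{\lambda,u}(Q)\ge\delta$, for any fixed $\delta>0$.

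Let $\F_{\lambda,u}(Q)<\delta$ with $\delta$ small. Then Lemma~\ref{lem:fertile} and Theorem~\ref{thm:gibbs} apply. By Theorem~\ref{thm:vp}, $\rho'=\rho(Q)$ is a subgradient of $P$ at $\lambda'$, and
\[
\F_{\lambda,u}(Q)=\big[P(\lambda)-P(\lambda')-\rho'(\lambda-\lambda')\big]+\tfrac12\rho'|u'-u|^2 .
\]
Since $P$ is convex and $P''>0$ on $J$, the bracket is at least $c\min(|\lambda'-\lambda|^2,1)$. For small $\delta$, the parameter $\lambda'$ therefore lies in a fixed compact subset of $J$, and $\rho'=P'(\lambda')$. Lemma~\ref{lem:virial} and Taylor's formula give $|\mathcal R_{\lambda,u}(Q)|\le C|\lambda'-\lambda|^2+\rho'|u'-u|^2$.
\end{proof}

\subsection{The limit states}

Assume now the hypotheses of Theorem~\ref{thm:main}, and put
\[
h_\ell(s)=\ell^{-d}\Ent\big(f_{\ell,s}\,\big|\,\mu_\ell^{\lambda(s),u(s)}\big),\qquad \bar h(s)=\limsup_{\ell\to\infty}h_\ell(s).
\]
By \eqref{eq:super}, $|\sum_iw(x_i/\ell,v_i)|\le\frac12\sum_i\eps_i+C\ell^d$. Hence \eqref{eq:ent} and Proposition~\ref{prop:diss} give, uniformly in $s\le T$,
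\begin{equation}\label{eq:apriori}
\Ent(f_{\ell,s}|\mu_\ell)+\Ent(f_{\ell,s}|\pi_\ell)+\E_{f_{\ell,s}}\sum_i\eps_i\le C\ell^d,\qquad h_\ell(s)\le C .
\end{equation}
In particular, the mean number of pairs with $|x_{ij}|<R$ is $O(\ell^d)$. Proposition~\ref{prop:diss}, applied on $[0,\ell t]$, therefore yields
\begin{equation}\label{eq:small}
\Big|\int_0^t\E_{f_{\ell,s}}\sum_{i<j}Y_{ij}^*g_{ij}\dd s\Big|\le\frac{C}{\sqrt{\gamma\ell}}\qquad\text{if }|g_{ij}|\le\ell^{-d}\,\mathbf 1_{\{|x_{ij}|<R\}} .
\end{equation}

Fix $t\in(0,T]$ and a subsequence along which $h_\ell(t)\to\bar h(t)$. For $y\in\T_1$, let $\omega_y\in\Omega$ be the periodically extended configuration seen from $\ell y$, and let $Q^\ell_{s,y}$ be its law under $f_{\ell,s}$. By \eqref{eq:apriori}, the measures $\mathbf Q_\ell=\mathrm ds\dd y\,Q^\ell_{s,y}$ on $[0,t]\times\T_1\times\Omega$ are tight. We pass to a weak limit $\mathbf Q=\mathrm ds\dd y\,Q_{s,y}$. Almost every $Q_{s,y}$ is a state, because translation by a fixed vector amounts to changing $y$ by $O(1/\ell)$.

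The torus contains $\lfloor\ell/k\rfloor^d$ disjoint cubes of side $k$, and entropy relative to a Poisson process is superadditive. We average over translates of these cubes, use lower semicontinuity as $\ell\to\infty$, and apply Fatou's lemma as $k\to\infty$. This gives
\[
\iint h(Q_{s,y})\dd s\dd y\le\liminf_\ell\int_0^t\ell^{-d}\Ent(f_{\ell,s}|\pi_\ell)\dd s .
\]
For continuous, compactly supported $\theta\ge0$ with $\int\theta=1$, put $\eps_\theta=\sum_i\theta(x_i)\eps_i$. Along a further subsequence, the \emph{energy defect}
\[
\mathfrak d=\lim_\ell\mathbf Q_\ell(\eps_\theta)-\mathbf Q(\eps_\theta)\ge0
\]
exists. It does not depend on $\theta$, by translation invariance. Almost every $Q_{s,y}$ is thus regular. By \eqref{eq:super}, the sums $\sum_{x_i\in\Lambda}(1+|v_i|)$ are uniformly integrable. So \eqref{eq:Z} and \eqref{eq:ent} imply
\begin{equation}\label{eq:lower}
\iint\F_{\lambda(s,y),u(s,y)}(Q_{s,y})\dd s\dd y+\mathfrak d\le\liminf_\ell\int_0^th_\ell(s)\dd s\le\int_0^t\bar h(s)\dd s .
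\end{equation}
If $O(s,y,\omega)$ is continuous and $|O|\le C(1+\eps_\theta)$, then Fatou's lemma for $C(1+\eps_\theta)\pm O$ shows
\begin{equation}\label{eq:defect}
\limsup_\ell|\mathbf Q_\ell(O)-\mathbf Q(O)|\le C\mathfrak d .
\end{equation}

\begin{proposition}\label{prop:balanced}
For almost every $(s,y)$, almost every ergodic component of $Q_{s,y}$ is balanced.
\end{proposition}
\begin{proof}
Fix $m$, $n$, a function $a\in C_c^\infty(U_{12})$ and $\eta\in C^1([0,t]\times\T_1)$. Choose $0\le b\in C_c^\infty(B_m)$ equal to $1$ at all positions that occur in the support of $a$, and put $E_b(\omega)=\exp(-\sum_ib(x_i))$. Then $\sum_{\mathbf z}|a(\mathbf z)|E_b(\omega\setminus\mathbf z)$ is bounded, and the same holds for the derivatives of $a$. Let $\mathbf C_n$ be the measure obtained by integrating the $n$-th Campbell measure of $Q_{s,y}$ against $\mathrm ds\dd y$.

\emph{Step 1: the noise.} Let $\Gamma(\mathbf x,\omega)$ be bounded, continuous and local. Set
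\[
g_{ij}=\int\eta(s,y)\sum_{\mathbf z}\frac{|x_{12}|}{\sigma_{12}}\,a(\mathbf z)\,(\Gamma E_b)(\mathbf x,\omega_y\setminus\mathbf z)\dd y,
\]
where the sum is over the tuples in $\omega_y$ whose first two entries are the particles $i,j$, in either order. Only a set of $y$ of measure $O(\ell^{-d})$ contributes. So \eqref{eq:small} applies, and $\gamma\ell\to\infty$ gives
\begin{equation}\label{eq:K}
\int\eta\,\Gamma E_b\,K_{12}^*a\dd\mathbf C_n=0 .
\end{equation}
By a monotone class argument and dominated convergence, \eqref{eq:K} holds for all measurable $\Gamma$ bounded by $C+C\sum_{x_i\in\Lambda}(1+|v_i|)$ with $\Lambda$ bounded.

\emph{Step 2: the Hamiltonian part.} Let $\Gamma(\omega)=\exp(-\sum_ib_1(z_i))$ with $0\le b_1\in C_c^\infty(\R^{2d})$. Put
\[
F(\omega)=\sum_{\mathbf z}a(\mathbf z)(\Gamma E_b)(\omega\setminus\mathbf z),\qquad \bar F=\int\eta(s,y)F(\omega_y)\dd y .
\]
Both $\bar F$ and $\partial_s\bar F$ are bounded, so It\^o's formula gives $\int_0^t\E_{f_{\ell,s}}L\bar F\dd s=O(1/\ell)$. Since $|Y_{ij}\bar F|\le C\ell^{-d}\mathbf 1_{\{|x_{ij}|<R\}}$, the contribution of $S$ is $O(\sqrt{\gamma/\ell})$ by \eqref{eq:small}. Hence $\mathbf Q_\ell(\eta AF)\to0$. The function $AF$ is continuous where the positions are distinct, and it is bounded by $C\sum_{x_i\in\Lambda}(1+|v_i|)$. We may therefore pass to the limit:
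\begin{equation}\label{eq:A}
\int\eta\,A(a\Gamma E_b)\dd\mathbf C_n=0 .
\end{equation}
Here $A$ acts on all particles of $\mathbf z\cup\omega$.

\emph{Step 3: the commutator.} Apply \eqref{eq:A} with $K_{12}^*a$ in place of $a$. The function $A(a\Gamma E_b)$ is a finite sum of terms $a'(\mathbf z)\Gamma'(\mathbf x,\omega)E_b$ to which \eqref{eq:K} applies. By \eqref{eq:comm}, the difference of the two identities is
\begin{equation}\label{eq:M}
\int\eta\,\Gamma E_b\,M_{12}^*a\dd\mathbf C_n=0 .
\end{equation}
This contains no derivative of $\Gamma$, so it extends to all bounded measurable $\Gamma(\omega)$.

The ergodic component $Q_\omega$ of $\omega$ is determined by spatial averages of countably many bounded local functions. It does not change when finitely many particles are added. In \eqref{eq:K} and \eqref{eq:M}, take $\Gamma=\zeta(Q_\omega)\mathbf 1_{\{\omega(B_m)=0\}}$ with $\zeta$ bounded and measurable. It follows that the densities of almost every component satisfy
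\[
\int q_{m,n}K_{12}^*a\dd\mathbf z=\int q_{m,n}M_{12}^*a\dd\mathbf z=0 .
\]
We obtain this first for a countable dense family of $a$, and then, by mollification, for all Lipschitz $a$ with compact support in $U_{12}$. Replacing $a$ by $\mathrm e^{\mathcal H}a$ and using the symmetry of $q_{m,n}$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi_s=\ell^{-d}\sum_iw(s,x_i/\ell,v_i)$, where $w$ is formed from $\lambda(s),u(s)$ as in \eqref{eq:ent}. Since $\Ent(f_{\ell,t}|\mu_\ell)\le\Ent(f_{\ell,0}|\mu_\ell)$, formulas \eqref{eq:Z}, \eqref{eq:ent} and It\^o's formula give
\[
h_\ell(t)\le\iint\partial_sP(\lambda)\dd s\dd y-\int_0^t\E_{f_{\ell,s}}\big(\partial_s\Psi_s-\ell A\Psi_s+\ell S\Psi_s\big)\dd s+o(1).
\]
The function $\Psi_s$ is affine in the velocities, and
\[
\ell\,Y_{ij}\Psi_s=\ell^{1-d}\sigma_{ij}\,e_{ij}\cdot\big(u(s,x_i/\ell)-u(s,x_j/\ell)\big)=O(\ell^{-d}).
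\]
Thus \eqref{eq:small} gives
\begin{equation}\label{eq:viscous}
\Big|\int_0^t\E_{f_{\ell,s}}\,\ell S\Psi_s\dd s\Big|\le C\sqrt{\gamma/\ell}\to0 .
\end{equation}

With $\mathsf D=\partial_s+u\cdot\nabla$, the system \eqref{eq:euler} reads
\begin{equation}\label{eq:sym}
\mathsf Du=-\nabla\lambda,\qquad P''(\lambda)\,\mathsf D\lambda=-P'(\lambda)\Div u .
\end{equation}
The first equation implies $(\partial_s+v\cdot\nabla_y)w=\mathsf D\lambda+\nabla u:(v-u)\otimes(v-u)$. The force term in $-\ell A\Psi_s$ is
\[
-\ell^{1-d}\sum_{i<j}\nabla\phi(x_{ij})\cdot\big(u(s,x_i/\ell)-u(s,x_j/\ell)\big).
\]
The first derivatives of $\lambda$ and $u$ are uniformly continuous. Together with \eqref{eq:apriori}, this yields
\[
\int_0^t\E_{f_{\ell,s}}(\partial_s\Psi_s-\ell A\Psi_s)\dd s=\mathbf Q_\ell(O)+o(1),\qquad O=\sum_i\theta(x_i)\big(\mathsf D\lambda+\nabla u:\Pi_{u,i}\big),
\]
with the coefficients evaluated at $(s,y)$. The function $O$ is continuous. By \eqref{eq:super}, $|O|\le C(1+\eps_{\theta'})$ if $\theta'$ is positive on a large enough ball, so \eqref{eq:defect} applies. Moreover,
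\[
\int\partial_sP(\lambda)\dd y=\int\big(P'(\lambda)\mathsf D\lambda+P(\lambda)\Div u\big)\dd y .
\]
Using the second equation in \eqref{eq:sym}, we arrive at
\[
\bar h(t)\le-\iint\nabla u:\mathcal R_{\lambda,u}(Q_{s,y})\dd s\dd y+C\mathfrak d .
\]
Both $\mathcal R_{\lambda,u}$ and $\F_{\lambda,u}$ are averages of their values on the ergodic components. Propositions~\ref{prop:rem} and~\ref{prop:balanced}, followed by \eqref{eq:lower}, therefore give $\bar h(t)\le C\int_0^t\bar h(s)\dd s$, with $C$ independent of $t$. Since $\bar h$ is bounded, Gronwall's lemma shows $\bar h=0$.
\end{proof}

\section{Essential m-dissipativity of the DPD operator}\label{sec:core}

Here we prove Theorem~\ref{thm:core}. The coefficients of $L$ are locally Lipschitz on $E$, but they may be discontinuous where two positions coincide.

\subsection{The core property}

Let $\varphi$ denote a smooth cutoff with values in $[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. For large $k$, put $\chi_k=\varphi(v/k)\prod_{i<j}(1-\varphi(kx_{ij}))\in D$. Then $\chi_k\to1$ on $E$, and
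\[
|L\chi_k|\le C\mathbf 1_{\{|v|\ge k\}}+Ck|v|\sum_{i<j}\mathbf 1_{\{|x_{ij}|\le2/k\}} .
\]
As $d\ge2$, the right side is bounded in $H$, and it tends to zero pointwise. Hence $L\chi_k\to0$ weakly in $H$. In particular, $1$ lies in the domain of the closure and $L1=0$.

Integration by parts shows that $(L,D)$ is dissipative. Let $f\in H$ be orthogonal to $(1-L)D$. Then $f=(S+A)f$ in distributions on $E$. Write $S+A=\gamma\sum Y_{ij}^2+Y_0$, where $Y_0$ is a locally Lipschitz vector field. Let $J_\delta$ be convolution in $(x,v)$ with a smooth kernel $j_\delta$ of scale $\delta$. For $Y=Y_{ij}=c(x)\cdot\nabla_v$, we have
\[
[J_\delta,Y^2]=2Y[J_\delta,Y]+[[J_\delta,Y],Y].
\]
By Friedrichs' lemma \cite[Lemma~II.1]{DL}, $[J_\delta,Y]f$ and $[J_\delta,Y_0]f$ tend to zero in $L^2_{\mathrm{loc}}(E)$. The double commutator has the kernel $((c(x')-c(x))\cdot\nabla_v)^2j_\delta(z-z')$. It is therefore locally bounded on $L^2$, uniformly in $\delta$. It tends to zero on smooth functions, and hence on $f$. So $f_\delta=J_\delta f$ satisfies
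\[
f_\delta=(S+A)f_\delta+\sum_{i<j}Y_{ij}\varrho_{ij}^\delta+\varrho_0^\delta,\qquad \varrho_{ij}^\delta,\varrho_0^\delta\to0\ \text{ in }L^2_{\mathrm{loc}}(E).
\]
Let $\beta(r)=\sqrt{1+r^2}$. Multiplying by $\chi_k\beta'(f_\delta)$ and integrating gives, for fixed $k$,
\[
\int\chi_kf_\delta\beta'(f_\delta)\dd\mu=\int\beta(f_\delta)L\chi_k\dd\mu-\sum_{i<j}\int\chi_k\beta''(f_\delta)\big(\gamma|Y_{ij}f_\delta|^2+\varrho_{ij}^\delta Y_{ij}f_\delta\big)\dd\mu+o(1).
\]
The last bracket is at least $-|\varrho_{ij}^\delta|^2/(4\gamma)$, and $0\le\beta''\le1$. Letting $\delta\to0$ and then $k\to\infty$ yields $\int f^2(1+f^2)^{-1/2}\dd\mu\le0$. Hence $f=0$, and $(L,D)$ is essentially m-dissipative.

The reflection $v\mapsto-v$ transforms $L$ into $S+A$, which therefore has the same properties. Its closure is an m-dissipative restriction of $L^*$, so it equals $L^*$.

\subsection{The associated process}

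Equation \eqref{eq:sde} has a unique strong solution $z_t$ up to its exit time $\tau$ from $E$. Put $p_tg(z)=\E_z[g(z_t);t<\tau]$.

Mollify $\Phi$ and the coefficients of the $Y_{ij}$. The resulting equation has smooth coefficients of linear growth. Its Gibbs measure is infinitesimally invariant, hence invariant \cite[Theorem~4.9.17]{EK}. Its solutions converge in probability to $z_t$ up to the exit time from any compact subset of $E$. Fatou's lemma gives $\int p_tg\dd\mu\le\int g\dd\mu$ for $0\le g\in C_c(E)$, so $p_t$ is a contraction on $H$.

For $g\in D$ and $\kappa>0$, It\^o's formula gives $\int_0^\infty\mathrm e^{-\kappa t}p_t(\kappa-L)g\dd t=g$. The resolvents of $p_t$ and $T_t$ thus agree on the dense set $(\kappa-L)D$, and $p_t=T_t$. Finally, $T_t1=1$ shows that $\tau=\infty$ almost surely for almost every initial point. This proves Theorem~\ref{thm:core}.

\section{Classification of balanced states}\label{sec:gibbs}

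To prove Theorem~\ref{thm:gibbs}, we first extend the identities of Definition~\ref{def:balanced} to distant pairs.

\subsection{Linked particles}

Fix $m$, $n$ and $g=\mathrm e^{\mathcal H}q_{m,n}$. Two indices $i,j$ are \emph{linked at} $\mathbf x\in B_m^n$ if $K_{ij}g=M_{ij}g=0$ on $U\times\R^{dn}$ for some neighbourhood $U$ of $\mathbf x$. A set of indices is linked if all its pairs are. Any two particles in $B_{m-R}$ at distance less than $r_0$ are linked. This includes $x_i=x_j$, because $K_{ij}\varphi(kx_{ij})=0$, while $M_{ij}\varphi(kx_{ij})$ is bounded and tends to zero almost everywhere.

For $I\subset\{1,\dots,n\}$, let $V_I\subset\R^n$ consist of the vectors supported in $I$ whose entries sum to zero. Endomorphisms of $V_I$ are extended by zero on $V_I^\perp$, and elements of $GL(V_I)$ by the identity. These matrices act on the particle index of $\mathbf x$ and $\mathbf v$. For a matrix $X$ and a symmetric matrix $W$, put
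\[
M_X=(X\mathbf x)\cdot\nabla_{\mathbf x}-(X^T\mathbf v)\cdot\nabla_{\mathbf v},\qquad K_W=(W\mathbf x)\cdot\nabla_{\mathbf v}.
\]
Let $\mathfrak g_I$ be the span of these fields for $X,W\in\operatorname{End}(V_I)$.

\begin{lemma}\label{lem:link}
\emph{(i)} Being linked at $\mathbf x$ is an equivalence relation. A set $I$ is linked at $\mathbf x$ if and only if $\mathfrak g_I$ annihilates $g$ for all positions near $\mathbf x$.

\emph{(ii)} Let $G_s$, $0\le s\le1$, be a piecewise smooth path in $GL(V_I)$ with $G_0=\Id$, and let $I$ be linked at every $G_s\mathbf x$. If $I'\supset I$ is linked at $G_1\mathbf x$, then $I'$ is linked at $\mathbf x$.
\end{lemma}
\begin{proof}
(i) The smooth vector fields that annihilate $g$ on an open set form a Lie algebra. We have $[M_X,M_{X'}]=-M_{[X,X']}$ and $[M_X,K_W]=K_{WX+X^TW}$. Let $\mathbf 1_i$ be the standard basis vectors of $\R^n$. For distinct $i,j,k$, put $\alpha=\mathbf 1_i-\mathbf 1_j$ and $\beta=\mathbf 1_j-\mathbf 1_k$. Then $M_{ij}=M_{\alpha\alpha^T}$ and $K_{ij}=K_{\alpha\alpha^T}$. Moreover,
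\[
[\alpha\alpha^T,\beta\beta^T]=\beta\alpha^T-\alpha\beta^T,\qquad
[\alpha\alpha^T,\alpha\beta^T-\beta\alpha^T]=2(\alpha\beta^T+\beta\alpha^T+\alpha\alpha^T).
\]
If $i,j$ and $j,k$ are linked, then $g$ is therefore annihilated by $M_{\alpha\beta^T}$ and $M_{\beta\alpha^T}$, and also by $[M_{\alpha\beta^T},K_{\alpha\alpha^T}]=2K_{\alpha\beta^T+\beta\alpha^T}$. Expanding $(\alpha+\beta)(\alpha+\beta)^T$ shows that $i,k$ are linked. For $i,j,k\in I$, the matrices $\alpha\alpha^T$ and $\alpha\beta^T$ span $\operatorname{End}(V_I)$, and their symmetric parts span its symmetric elements. This proves the second statement.

(ii) Put $\hat G_s(\mathbf x',\mathbf v)=(G_s\mathbf x',G_s^{-T}\mathbf v)$. In distributions, $\partial_s(g\circ\hat G_s)=(M_{X_s}g)\circ\hat G_s$ with $X_s=\dot G_sG_s^{-1}\in\operatorname{End}(V_I)$. By (i) and compactness of the path, this vanishes for all $s$ when $\mathbf x'$ is near $\mathbf x$. So $g=g\circ\hat G_1$ there. Conjugation by $\hat G_1$ sends $M_X$ to $M_{G_1^{-1}XG_1}$ and $K_W$ to $K_{G_1^TWG_1}$. It thus preserves $\mathfrak g_{I'}$.
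\end{proof}

\subsection{Growth of clusters}

A \emph{tower of height $k$} at $\mathbf x$ is a chain of index sets $I_0\subset\dots\subset I_k$ with three properties:
\begin{itemize}
\item the positions in $I_0$ span $\R^d$ affinely;
\item the positions in $I_j$ have diameter less than $2^jr_0$, for $j\le k$;
\item $|I_j|\ge2^{j+2}+1$ for $j<k$.
\end{itemize}
The tower is \emph{interior} if the closed $2^{k+1}r_0$-neighbourhood of the convex hull of the positions in $I_k$ lies in $B_{m-R}$.

\begin{lemma}\label{lem:tower}
The top set $I_k$ of an interior tower is linked.
\end{lemma}
\begin{proof}
We use induction on $k$, simultaneously for all $\mathbf x$. The case $k=0$ is clear. Let $k\ge1$, $I=I_{k-1}$ and $l\in I_k\setminus I$. By Lemma~\ref{lem:link}(i), it suffices to link $I\cup\{l\}$. Let $\bar x$ be the barycentre of the positions in $I$. Then
\[
|x_l-\bar x|<2^kr_0\le(|I|-1)r_0/2 .
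\]

First contract $I$ towards $\bar x$, using the multiples of the identity of $V_I$ from $1$ down to a small $\delta>0$. Along the way $I_0\subset\dots\subset I_{k-1}$ remains an interior tower. So $I$ remains linked, by the induction hypothesis.

Next we stretch $I$ towards $x_l$. The original positions in $I$ span affinely, so there is $\eta\in V_I$ with $\sum_i\eta_ix_i=x_l-\bar x$. Choose $\xi\in V_I$ whose entries on $I$ are equally spaced from $-1$ to $1$. Replacing $\xi$ by $-\xi$ if necessary, we have $\xi\cdot\eta\ge0$. The maps $\delta\,\Id+s\,\xi\eta^T$, $0\le s\le1$, are then invertible on $V_I$. They send $x_i$ to
\[
\bar x+\delta(x_i-\bar x)+s\,\xi_i(x_l-\bar x),\qquad i\in I .
\]
For small $\delta$, these points lie in $B_{m-R}$, and consecutive ones are at distance at most
\[
\frac{2|x_l-\bar x|}{|I|-1}+O(\delta)<r_0 .
\]
Hence $I$ stays linked. At $s=1$, the particle with $\xi_i=1$ is within $O(\delta)$ of $x_l$, so $I\cup\{l\}$ is linked there. Lemma~\ref{lem:link}(ii) transfers this back to $\mathbf x$.
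\end{proof}

\subsection{Proof of Theorem~\ref{thm:gibbs}}

By ergodicity there is almost surely a fertile particle. In particular, $\rho=\rho(Q)>0$.

\emph{Step 1: all pairs.} Fix a ball $B$. Let $\mathcal A_m$ be the event that, for some $k\ge1$, the configuration contains a tower $I_0\subset\dots\subset I_{k-1}$ with $|I_{k-1}|\ge2^{k+1}+1$, such that the convex hull of $\bar B$ and the positions in $I_{k-1}$ has diameter less than $2^kr_0$ and has its closed $2^{k+1}r_0$-neighbourhood in $B_{m-R}$. This is an open condition on the positions in $B_m$, and it increases with $m$. If $\omega\in\mathcal A_m$, any two further particles in $B$ complete an interior tower of height $k$. They are therefore linked, by Lemma~\ref{lem:tower}.

Delete two particles from a configuration in general position which has a fertile particle at $x$. At least $2^{j+3}+d-2$ particles remain in each ball $B_{2^{j-1}r_0}(x)$, and they form towers of every height. Thus the remaining configuration lies in $\bigcup_m\mathcal A_m$, for $\mathsf C_2$-almost all $(\mathbf z,\omega)$.

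Now integrate $K_{12}g=M_{12}g=0$ against $\mathrm e^{-\mathcal H}a(z_1,z_2)\Gamma\,\mathbf 1_{\mathcal A_m}$, sum over $n$ with weights $1/(n-2)!$, and let $m\to\infty$. We obtain
\begin{equation}\label{eq:global}
\int\Gamma\,K_{12}^*a\dd\mathsf C_2=0,\qquad\int\Gamma\,M_{12}^*a\dd\mathsf C_2=0
\end{equation}
for all $a\in C_c^\infty(\R^{4d})$ and all bounded local $\Gamma(\omega)$ for which the integrand is integrable. In the first identity it always is, and that identity extends to all bounded measurable $\Gamma$.

\emph{Step 2: the velocities.} The first identity says that $\mathrm e^{(|v_1|^2+|v_2|^2)/2}\mathsf C_2$ is invariant under the flow of $K_{12}$. Condition on all positions. Then, for each pair, $e_{ij}\cdot v_{ij}/\sqrt2$ is standard normal and independent of the orthogonal velocity coordinates.

Let $b^{ij}$ be the sequence with entry $x_{ij}$ at $i$, entry $-x_{ij}$ at $j$, and zeros elsewhere. The formula $\E\,\partial_\xi F=\E[(\xi\cdot v)F]$ holds for $\xi=b^{ij}$ and all $C_b^1$ functions $F$ of finitely many velocities. By linearity it holds on the span of the $b^{ij}$. Taking $F=\mathrm e^{\mathrm is\,\xi\cdot v}$ shows that $\xi\cdot v$ has law $\mathcal N(0,|\xi|^2)$ for $\xi$ in that span.

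Let now $\xi$ be any finitely supported sequence. For large $k$, consider the $N_k$ particles in $B_k$, with barycentre $\bar x_k$. They span affinely. So the orthogonal complement of their $b^{ij}$ consists of the infinitesimal rigid motions. Let
\[
\zeta^k_i=N_k^{-1}\sum_j\xi_j+\Theta_k(x_i-\bar x_k),\qquad\Theta_k^T=-\Theta_k,
\]
be the orthogonal projection of $\xi$ onto this complement. By the ergodic theorem,
\[
N_k\sim\rho|B_k|,\quad \bar x_k=o(k),\quad \sum_{x_i\in B_k}|v_i|=O(k^d),\quad \sum_{x_i\in B_k}|\Theta(x_i-\bar x_k)|^2\ge ck^{d+2}|\Theta|^2 .
\]
Hence $\Theta_k=o(k^{-d-1})$. It follows that $|\zeta^k|\to0$ and $\zeta^k\cdot v\to\sum_j\xi_j\cdot u'$ almost surely, where $u'=p(Q)/\rho$. The previous paragraph applies to $\xi-\zeta^k$. In the limit, $\sum_j\xi_j\cdot(v_j-u')$ has law $\mathcal N(0,|\xi|^2)$. So the velocities are independent with law $\mathcal N(u',\Id)$.

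\emph{Step 3: moving one particle.} From now on, configurations consist of positions only, and we write $Q$ for $Q^x$. In the second identity of \eqref{eq:global}, take $a=a_0(x_1,x_2)\varphi(\mathbf v/r)$ and let $r\to\infty$. Since $\E|v_{12}|^2=2d$, we get
\begin{equation}\label{eq:pos}
\int\Gamma\,\Big(x_{12}\cdot(\nabla_{x_1}-\nabla_{x_2})a_0-a_0\,x_{12}\cdot(\nabla_{x_1}-\nabla_{x_2})\Phi+2d\,a_0\Big)\dd\mathsf C_2=0 .
\end{equation}
Choose $a_0=a_1(x_1)\,k^{-d-1}\beta(x_2/k)$ with $a_1\in C_c^\infty(\R^d)$ and $\beta\in C_c^\infty(\R^d\setminus\{0\})$. Let $\Gamma$ be bounded and local, and let it vanish when more than a fixed number of particles lie within distance $R$ of the support of $a_1$. Then the integrand is integrable by \eqref{eq:super}. For large $k$, removing $x_2$ does not affect $\Gamma$.

The terms containing $\nabla_{x_2}a_0$ and $2d\,a_0$ are $O(1/k)$. The field $x_2\mapsto\beta(x_2/k)x_{12}$ is Lipschitz uniformly in $k$, and $\nabla\phi$ is odd. So the sum over $x_2$ of the term containing $\nabla_{x_2}\Phi$ is at most $Ck^{-d-1}$ times the number of interacting pairs in $B_{Ck}$. Its mean is also $O(1/k)$. Finally, the ergodic theorem gives
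\[
k^{-d-1}\sum_{x_2}\beta(x_2/k)\,x_{12}\to-\rho\int y\,\beta(y)\dd y\qquad\text{in }L^1(Q).
\]
This vector is arbitrary, so \eqref{eq:pos} yields
\[
\int\Gamma(\omega)\big(\nabla a_1(x)-a_1(x)\nabla_x\Phi(x|\omega)\big)\,\mathsf C_1(\mathrm dx,\mathrm d\omega)=0 .
\]
Thus, after restricting $\omega$ to $B_m$, the density of $\mathrm e^{\Phi(x|\omega)}\mathsf C_1$ does not depend on $x\in B_{m-R}$. For bounded $x$, this measure is finite on the local events that bound the number of nearby particles. Letting $m\to\infty$, we conclude that
\[
\mathsf C_1(\mathrm dx,\mathrm d\omega)=\mathrm e^{-\Phi(x|\omega)}\dd x\,\tilde Q(\mathrm d\omega)
\]
for a $\sigma$-finite, translation invariant measure $\tilde Q$.

\emph{Step 4: the Gibbs property.} This is the classical passage from canonical to grand canonical Gibbs measures, which is short for $\phi\ge0$. The function $\psi=\mathrm e^{-\Phi(0|\cdot)}$ takes values in $(0,1]$, and $\int\psi\dd\tilde Q=\rho$. By the mean ergodic theorem, its spatial averages $\psi_k$ over $B_k$ converge in $L^2(\tilde Q)$ to an invariant function $\bar\psi$. For local $F$ with $|F|\le C\psi$,
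\[
\int F\bar\psi\dd\tilde Q=\lim_k\int F\psi_k\dd\tilde Q=\lim_k\frac1{|B_k|}\,\E_Q\sum_{x_i\in B_k}F(\omega\setminus x_i)=\rho\,\E_QF .
\]
Hence $\bar\psi\tilde Q=\rho Q$. By ergodicity, $\bar\psi$ is $Q$-almost surely a positive constant. So, for some $\lambda'$, the restriction of $\tilde Q$ to $\{\bar\psi>0\}$ equals $\mathrm e^{\lambda'}Q$. This set is invariant and has finite measure, which gives
\[
\int_{\{\bar\psi>0\}}\psi\dd\tilde Q=\int\bar\psi\dd\tilde Q=\rho=\int\psi\dd\tilde Q .
\]
As $\psi>0$, its complement is $\tilde Q$-null. Therefore $\tilde Q=\mathrm e^{\lambda'}Q$, which is \eqref{eq:gnz}. This completes the proof of Theorem~\ref{thm:gibbs}.

\section{Applications}\label{sec:appl}

\subsection{Empirical density and momentum}

Assume the setting of Theorem~\ref{thm:main}. Fix $t\le T$ and continuous $\zeta_0:\T_1\to\R$, $\zeta:\T_1\to\R^d$, and put $\Xi=\sum_i\big(\zeta_0(x_i/\ell)+\zeta(x_i/\ell)\cdot v_i\big)$. Gaussian integration and \eqref{eq:Z} give
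\[
\ell^{-d}\log\int\mathrm e^{\kappa\Xi}\dd\mu_\ell^{\lambda,u}\to\int\Big(P\big(\lambda+\kappa\zeta_0+\kappa\,\zeta\cdot u+\tfrac12\kappa^2|\zeta|^2\big)-P(\lambda)\Big)\dd y ,
\]
with $\lambda,u$ taken at time $t$. The limit is differentiable at $\kappa=0$, with derivative $\int\rho\,(\zeta_0+\zeta\cdot u)\dd y$. Let $\mathcal B$ be the event that $\ell^{-d}\Xi$ deviates from this value by more than a fixed amount. Chebyshev's inequality gives $\mu_\ell^{\lambda,u}(\mathcal B)\le\mathrm e^{-c\ell^d}$ for large $\ell$. The entropy inequality then gives $f_{\ell,t}(\mathcal B)\le(\log2+\ell^dh_\ell(t))/(c\ell^d)\to0$. Thus, at time $\ell t$,
\[
\ell^{-d}\sum_i\delta_{x_i/\ell}\to\rho(t,y)\dd y,\qquad \ell^{-d}\sum_iv_i\,\delta_{x_i/\ell}\to(\rho u)(t,y)\dd y
\]
weakly in probability.

\subsection{The standard model}

The choice of Groot and Warren \cite{GW} is $\sigma(r)=(1-r/R)_+$ and $\phi(x)=\frac{aR}2(1-|x|/R)_+^2$ with $a>0$. It satisfies (P) and ($\Sigma$).

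For every potential satisfying (P), the pressure is analytic in $\mathrm e^\lambda$ near zero, with $P(\lambda)=\mathrm e^\lambda+O(\mathrm e^{2\lambda})$, see \cite[Chapter~4]{Ru}. So one may take $J=(-\infty,\lambda_0)$ for some $\lambda_0$. After multiplying its first equation by $P'(\lambda)$, the system \eqref{eq:sym} is symmetric hyperbolic. Smooth initial data with $\lambda<\lambda_0$ therefore have a $C^1$ solution on some interval $[0,T]$, see \cite{Ka}. Started from the corresponding local Gibbs measure, DPD converges to this solution without any further hypothesis.

\subsection{Dense states}

Taking $k=-1$ in \eqref{eq:count} shows that every state of density greater than $2^{d-1}C_dr_0^{-d}$ has fertile particles. By Theorem~\ref{thm:gibbs}, every ergodic balanced state above this density is a Gibbs state with Maxwellian velocities, whether or not it is close to equilibrium.

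\end{document}
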